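\documentclass[a4paper]{article}
\usepackage{geometry,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Known result}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\MM}{\mathbb M}
\newcommand{\Sy}{\mathbb S}
\newcommand{\Nev}{\mathcal N_0}
\newcommand{\Ent}{\mathcal E}
\newcommand{\Pol}{\mathcal P}
\newcommand{\cc}{\mathfrak c}
\newcommand{\eps}{\varepsilon}
\newcommand{\rd}{\mathrm d}
\newcommand{\Prob}{\mathbf P}
\newcommand{\Ex}{\mathbf E}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\Bi}{Bi}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sgn}{sgn}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

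\begin{document}

\begin{flushleft}
{\Large\bf Inverse Spectral Theorems for Canonical Systems\\[0.5ex] with a Singular Endpoint of Finite Order}
\end{flushleft}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\small\noindent\textbf{Abstract:}
In Part I we solve the inverse spectral problem for all canonical systems $y'=zJHy$ whose spectrum at the left endpoint is discrete with finite convergence exponent. For every even $d$, the systems with resolvents of Schatten class $\mathfrak S_d$ at that endpoint correspond bijectively to pairs consisting of a measure from an explicit class $\MM_d$ and $d-1$ arbitrary real numbers. The case $d=2$ is de~Branges' Hilbert--Schmidt class, where an inverse theorem of Langer and Woracek required an additional recursive hypothesis. In Part II we extend their existence and uniqueness theorems, with their normalization, from measures of power growth to the optimal range of subexponential growth. We also find all Hilbert--Schmidt systems with Lebesgue spectral measure, and characterize the spectral measures of Kotani's strings of entrance type.

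\medskip\noindent
\textbf{AMS MSC 2020:} 34A55, 34B20, 34L40, 30D15, 46E22\\
\textbf{Keywords:} canonical system, singular endpoint, inverse spectral theorem, Krein string}

\section{Introduction}

We study the canonical system
\begin{equation}\label{can}
 y'(x)=zJH(x)y(x),\quad x\in(a,b),\qquad J=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.
\end{equation}
The \emph{Hamiltonian} $H=(h_{ij})_{i,j=1}^2$ is real, non-negative, locally integrable and non-zero almost everywhere. An endpoint is in the limit circle case if $H$ is integrable there, and in the limit point case otherwise. The endpoint $b$ is always in the limit point case.

\medskip\noindent\textbf{Measures of power growth.}\\
If $a$ is in the limit circle case, de~Branges' theorem \cite{dB,Wi} says that every measure with $\int(1+t^2)^{-1}\rd\mu<\infty$ is the spectral measure of an essentially unique Hamiltonian. Langer and Woracek \cite[Theorems~6.1, 6.2]{LW} extended this to measures of power growth. Their Hamiltonians satisfy de~Branges' conditions
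\[
 \text{(I)}\quad m(x):=\int_a^xh_{22}<\infty,\qquad\qquad
 \text{(HS)}\quad \int_a^{x_0}m(x)h_{11}(x)\,\rd x<\infty
\]
from \cite[Theorem~41]{dB}, and a recursive condition $(\Delta)$ which makes Pontryagin space models available. Their spectral measure is attached to the solution with
\begin{equation}\label{N}
 \lim_{x\searrow a}\varphi(x;z)=(0,1)^T,\qquad z\in\C.
\end{equation}
They point out that under (I) and (HS) alone there was no description of the measures and no inverse theorem.

\medskip\noindent\textbf{Beyond power growth.}\\
Romanov and Woracek \cite{RW} determined when the spectrum at a singular endpoint is discrete, and when the resolvents belong to $\mathfrak S_p$, $p>1$. Measures associated with general chains of de~Branges spaces are discussed in \cite[\S5]{ELW}. The closest inverse results known to us concern strings, that is, diagonal Hamiltonians. For those satisfying (I) and (HS), Kotani proved uniqueness \cite{K75,K76} and gave sufficient conditions for existence \cite{K75,K13}; he records in \cite[\S2]{K13} that no characterization of the spectral measures is known. Eckhardt \cite{E} solved the problem for strings on a finite interval with trace class resolvents.

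\medskip\noindent\textbf{Main results.}\\
For even $d\ge2$ let $\HH_d$ be the class of Hamiltonians with (I) whose resolvents at $a$ belong to $\mathfrak S_d$. Thus $\HH_2$ is given by (I) and (HS). Up to a rotation, and up to an initial interval that plays no role, the classes $\HH_d$ exhaust the Hamiltonians whose spectrum at $a$ has finite convergence exponent \cite{RW}. A \emph{system} is a Hamiltonian together with a choice of the solution $\varphi$ that defines the Fourier transform. We prove the following.
\begin{enumerate}
\item[(1)] The spectral measures of systems with $H\in\HH_d$ form an explicit class $\MM_d$. The systems with a given measure are parameterized bijectively by $\R^{d-1}$ (Theorem~\ref{main}).
\item[(2)] If $\int e^{-\eps|t|}\rd\mu<\infty$ for all $\eps>0$, then exactly one system with $H\in\HH_2$ and spectral measure $\mu$ satisfies \eqref{N} (Theorem~\ref{subexp}). For $e^{\eps t}\rd t$, $\eps\ne0$, there is none.
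\item[(3)] The additional parameters cannot be dispensed with: for $d=2$, Lebesgue measure belongs precisely to the free system and the rescaled Airy systems (Theorem~\ref{airy}).
\item[(4)] Diagonal Hamiltonians in $\HH_2$ correspond bijectively to even measures in $\MM_2$ (Theorem~\ref{strings}). This answers Kotani's question.
\end{enumerate}
We do not treat infinite convergence exponent, and we do not extend the local uniqueness theorem of \cite{LW}.

\medskip\noindent\textbf{Methods employed.}\\
No indefinite spaces are used. We encode a system by one function, the remainder in Weyl's limit formula. Uniqueness and compactness both follow by counting the tracts of the argument of an analytic function. Comparing two systems through an entire function and Carleman's method is the idea behind de~Branges' ordering theorem \cite[Theorem~35]{dB} and its variant \cite{K76}. For existence we deform compactly supported measures to $e^{2P}\mu$. These deformations are the flows of the Toda hierarchy; see \cite{Re2} for their relation to canonical systems. The random variables in Section~\ref{sec-sub} are adapted from \cite{K13}.

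\medskip\noindent\textbf{Organization.}\\
Part I introduces the classes (Section~\ref{sec-classes}), collects known results (Section~\ref{sec-pre}), and treats the direct and the inverse problem (Sections~\ref{sec-direct} and \ref{sec-inv}). Part II contains the applications (2)--(4).

\begin{center}{\Large\bf PART I:\\[1ex] General Theory}\end{center}

\section{The basic classes}\label{sec-classes}

Throughout, $d\ge2$ is even, and measures on $\R$ are positive and finite on compact sets. We write $\Pol_d$ for the $(d-1)$-dimensional space of real polynomials $P$ with $\deg P<d$ and $P(0)=0$.

\subsection{Hamiltonians and systems}

We always assume that $0<m(x)<\infty$ for $x\in(a,b)$, and put $m(b):=\int_a^bh_{22}$. Positivity only means that an initial interval on which $h_{22}=0$ has been removed.

\begin{definition}
We write $H\in\HH_d$ if, for some $x_0\in(a,b)$,
\begin{equation}\label{Sd}
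 \int_a^{x_0}\Bigl(m(x)\int_x^{x_0}h_{11}\Bigr)^{d/2}\frac{h_{22}(x)}{m(x)}\,\rd x<\infty .
\end{equation}
\end{definition}

\noindent
The limit circle case is included. For $d=2$, \eqref{Sd} is (HS) by Fubini's theorem.

\begin{definition}
A family $\varphi(\cdot\,;z)$, $z\in\C$, of non-trivial solutions of \eqref{can} is \emph{admissible} if
\begin{enumerate}
\item[(i)] $\varphi(x;\cdot)$ is real entire, $\varphi(x;0)=(0,1)^T$, and $\log^+\|\varphi(x;z)\|=o(|z|^d)$ for each $x$;
\item[(ii)] $\varphi_1(a;z)=0$ if $a$ is in the limit circle case, and $\int_a^{x_0}\varphi^*H\varphi<\infty$ for non-real $z$ otherwise.
\end{enumerate}
The set of \emph{systems} $(H,\varphi)$ with $H\in\HH_d$ and $\varphi$ admissible is denoted by $\Sy_d$. Two systems are \emph{equivalent} if one arises from the other by a reparameterization $(H,\varphi)\mapsto((H\circ\gamma)\gamma',\varphi\circ\gamma)$ and a transformation
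\begin{equation}\label{alpha}
 (H,\varphi)\mapsto\bigl(UHU^T,(U^T)^{-1}\varphi\bigr),\qquad U=\begin{pmatrix}1&\alpha\\0&1\end{pmatrix},\quad\alpha\in\R .
\end{equation}
Here $\gamma$ is an increasing bijection with $\gamma,\gamma^{-1}$ locally absolutely continuous.
\end{definition}

\noindent
The same ambiguities occur in de~Branges' theorem and in \cite{LW}.

\subsection{Entire functions and measures}

Let $E(w)=(1-w)\exp(w+\dots+\frac{w^{d-1}}{d-1})$, and let $\Ent_d$ be the set of functions
\[
 F(z)=e^{P(z)}\prod_jE(z/t_j),\qquad P\in\Pol_d,\quad t_j\in\R\setminus\{0\},\quad\sum_jt_j^{-d}<\infty .
\]
Since $d$ is even, Lindel\"of's theorem \cite[\S2.10]{Bo} shows that these are exactly the real entire functions with only real zeros, $F(0)=1$ and $\log^+|F|=o(|z|^d)$. In the upper half-plane $\C^+$ we use the branch of $\log F$ that vanishes at $0$. By dominated convergence, $\sum_j\min\{|r/t_j|^d,|r/t_j|^{d-1}\}=o(r^d)$. The usual estimates for $E$ therefore give
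\begin{gather}
 \arg F=o(|z|^d)\ \text{ uniformly in }\C^+,\qquad \log F=o(|z|^d)\ \text{ in Stolz angles},\label{argF}\\
 |F(t)|=e^{o(r^d)}\prod_{|t_j|\le2r}\Bigl|1-\frac t{t_j}\Bigr|\ \text{ uniformly on }[-r,r],\qquad
 \prod_{|t_j|\le2r}\Bigl(1+\frac r{|t_j|}\Bigr)=e^{o(r^d)}.\label{modF}
\end{gather}

\begin{definition}
For a measure $\mu$ and $r,\eps>0$ let $N_\eps(r)$ be the least $n\ge0$ such that
\begin{equation}\label{chr}
 \min_{s_1,\dots,s_n\in\R}\ \int_{[-r,r]}\prod_{i=1}^n\Bigl(\frac{t-s_i}{2r}\Bigr)^2\rd\mu(t)\le e^{\eps r^d}.
\end{equation}
We write $\mu\in\MM_d$ if $\sum_{j\ge1}2^{-jd}N_\eps(2^j)<\infty$ for every $\eps>0$.
\end{definition}

\noindent
The minimum is attained with $s_i\in[-r,r]$ and is at most $4^{-n}\mu([-r,r])$. When positive, it is $(2r)^{-2n}$ times a quotient of consecutive Hankel determinants of $\mu|_{[-r,r]}$. The class $\MM_d$ contains every measure with $\mu([-r,r])\le e^{o(r^d)}$. It also contains every measure, of whatever growth, carried by a sequence with $\sum t_j^{-d}<\infty$.

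\begin{proposition}\label{class}
We have $\mu\in\MM_d$ if and only if $\Ent_d\cap L^2(\mu)\ne\emptyset$.
\end{proposition}

\begin{proof}
Let $F\in\Ent_d\cap L^2(\mu)$. If $|t_j|\le2r$, then $|1-t/t_j|\ge|t-t_j|/(2r)$. Hence \eqref{modF} gives $N_\eps(r)\le\#\{j:|t_j|\le2r\}$ for large $r$, and $\mu\in\MM_d$.

Conversely, let $\mu\in\MM_d$. Choose $\eps_j\to0$ so slowly that $n_j:=N_{\eps_j}(2^j)$ satisfies $\sum2^{-jd}n_j<\infty$. Among the $n_j$ minimizing points for $r=2^j$ keep those with $|s|\ge r/4$. The points kept, for all $j$ together, are the zeros of some $F_0\in\Ent_d$. On $I_j:=\{r/2<|t|\le r\}$ the number $8|t-s|/(2r)$ dominates $|1-t/s|$ if $s$ was kept, and dominates $1$ otherwise. By \eqref{modF},
\[
 \int_{I_j}F_0^2\,\rd\mu\le64^{n_j}e^{o(2^{jd})}\le2^{-j}\exp(\delta_j^22^{jd})
\]
with a positive sequence $\delta_j\searrow0$.

It remains to find a multiplier. Put $\eta_j=(\delta_1+\dots+\delta_j)/j\ge\delta_j$ and $b_j=\eta_j-\eta_{j+1}$. Since $j\eta_j$ increases, $0\le b_l\le j\eta_j/l^2$ for $l\le j$. Let $F_1(z)=\prod_lE(2^{-l}z)^{\lceil b_l2^{ld}\rceil}\in\Ent_d$. For real $w$ we have $\log|E(w)|\le-cw^d$ if $|w|\le\frac12$, and $\log|E(w)|\le C|w|^{d-1}$ otherwise. Thus, on $I_j$ with $j$ large,
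\[
 2^{-jd}\log|F_1|\le-c\eta_{j+1}+C\sum_{l\le j}b_l2^{l-j}+C2^{-j}=-c\eta_{j+1}+o(\eta_j)\le-c'\delta_j .
\]
Therefore $F_0F_1\in L^2(\mu)$.
\end{proof}

\section{Preliminaries}\label{sec-pre}

Let $\Nev$ be the Nevanlinna class: the functions analytic on $\C\setminus\R$ with $G(\bar z)=\overline{G(z)}$ and $\Im G\ge0$ in $\C^+$. The measure and the linear term of $G$ are those in its Herglotz representation. If $G\not\equiv0$, then
\begin{equation}\label{nev}
 |G(z)|^{\pm1}\le C(1+|z|^2)/|\Im z| .
\end{equation}

\begin{fact}[de~Branges; see \cite{dB,Wi,Wi2,Re}]\label{dB}
For a Hamiltonian on $[0,\infty)$ with trace $1$ and non-real $z$, let $\psi$ be the solution with $\int\psi^*H\psi<\infty$, which is unique up to a factor. The \emph{Weyl coefficient} is $q=-\psi_2(0)/\psi_1(0)$, and $\Im z\int\psi^*H\psi=\Im(\psi_1(0)\overline{\psi_2(0)})$. The map $H\mapsto q$ is a bijection onto $\Nev\cup\{\infty\}$. If $q_n\to q$ locally uniformly, then $\int_0^xH_n$ and the fundamental matrices converge locally uniformly in $(x,z)$. The linear coefficient of $q$ is the length of the initial interval on which $h_{22}=0$, and the mass of $q$ at $0$ is $1/\int_0^\infty h_{22}$. Fundamental matrices are of Cartwright class in $z$.
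\end{fact}

Given $H$ on $(a,b)$ and a point $x$, we apply this to both sides of $x$. If $a$ is in the limit circle case, we first continue $H$ to the left by $\diag(1,0)$ on a half-line. With the solutions $\psi^\pm$ that are square integrable to the right and to the left, respectively, the functions
\[
 q_\pm=\mp\psi_2^\pm(x)/\psi_1^\pm(x)
\]
are the Weyl coefficients of the right part of $H$ and of its reflected left part (in which $h_{12}$ changes sign). The mass of $q_-$ at $0$ is $1/m(x)$. The transformation \eqref{alpha} changes $q_\pm$ to $q_\pm\pm\alpha$.

\begin{fact}[Romanov--Woracek \cite{RW}]\label{RW}
Condition \eqref{Sd} holds if and only if $q_-$ is meromorphic in $\C$ and its non-zero poles satisfy $\sum t^{-d}<\infty$.
\end{fact}

\noindent
This combines their discreteness and summability criteria. The former, $m(x)\int_x^{x_0}h_{11}\to0$, follows from \eqref{Sd} by integrating over the interval on which $m$ grows from $m(x)/2$ to $m(x)$. The limit circle case is trivial.

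\begin{fact}[Denjoy--Carleman--Ahlfors theorem; Heins \cite{He}]\label{DCA}
Let $u_1,\dots,u_l\ge0$ be continuous and subharmonic in $\C$, and let the sets $\{u_j>0\}$ be non-empty, pairwise disjoint and contained in $\C^+$. Then $u_1+\dots+u_l$ is not $o(|z|^l)$.
\end{fact}

\noindent
This is the usual statement for the $2l$ functions $u_j(z)$, $u_j(\bar z)$.

\begin{lemma}\label{div}
If $f$ is analytic on $|z|\le R$ and $|f(z)|\le M(R/|\Im z|)^l$ for $|z|=R$, then $|f|\le CM$ on $|z|\le r<R$, where $C$ depends only on $l$ and $r/R$.
\end{lemma}

\begin{proof}
Estimate $\log|f/M|$ by its Poisson integral, and note that $\log|\sin\vartheta|$ is integrable.
\end{proof}

\section{The spectral measure and the remainders}\label{sec-direct}

We write $\varphi(x;\cdot)=(-B,A)^T$, so that $q_-=-A/B$.

\begin{lemma}\label{adm}
An admissible solution exists if and only if $H\in\HH_d$. It is unique up to a factor $e^P$, $P\in\Pol_d$, and $B(z)=m(x)zk_x(z)$ with $k_x\in\Ent_d$.
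\end{lemma}

\begin{proof}
If $\varphi$ is admissible, the zeros of $B$ are the poles of $q_-$, and $B'(0)=m(x)$. Hence $k_x\in\Ent_d$, its zeros are determined by $H$, and $H\in\HH_d$ by \ref{RW}. Conversely, let $H\in\HH_d$. Fix $x$, form $k_x\in\Ent_d$ from the non-zero poles of $q_-$, and put $A=-q_-B$. By \eqref{nev} and Lemma~\ref{div}, $\log^+|A|=o(|z|^d)$. The solution with value $(-B,A)^T$ at $x$ is admissible.
\end{proof}

Let $(H,\varphi)\in\Sy_d$. As for Schr\"odinger operators \cite{GZ,KST}, choose a real entire solution $\theta$ with $\theta_1\varphi_2-\theta_2\varphi_1=1$; this is possible since $A$ and $B$ have no common zeros. The \emph{singular Weyl coefficient} $q$ is defined on $\C\setminus\R$ by requiring that $\psi=\theta-q\varphi$ be square integrable at $b$. It is unique up to a real entire summand. If $m(x)<m(b)$, then $q_+\ne\infty$, and we put
\begin{equation}\label{Qx}
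 Q_x:=q-\frac{\theta_1(x)}{\varphi_1(x)}=-\frac{\psi_1(x)}{\varphi_1(x)}=\frac{-1}{B^2(q_++q_-)} .
\end{equation}
This function depends on $x$ only through $m(x)$, because first components of solutions are constant where $h_{22}=0$.

Both $B^2(q-\theta_1/\varphi_1)$ and $A^2(q-\theta_2/\varphi_2)=(q_+^{-1}+q_-^{-1})^{-1}$ belong to $\Nev$, and at each real point $A$ or $B$ is non-zero. By Stieltjes inversion there is a unique measure $\mu$ such that, with
\[
 C_r(z)=C_r^\mu(z):=\int_{(-r,r)}\frac{\rd\mu(t)}{t-z},
\]
the function $q-C_r$ extends analytically to $|z|<r$ for every $r$. We call $\mu$ the \emph{spectral measure} of $(H,\varphi)$. It is the measure for the Fourier transform $f\mapsto\int\varphi^THf$: the Weyl matrix at $x$ equals $q\varphi\varphi^T$ up to an entire summand, so the usual matrix spectral measure is $\varphi\varphi^T\rd\mu$. In the situation of \cite{LW} it is the measure defined there. Replacing $\varphi$ by $e^P\varphi$ changes $\mu$ to $e^{-2P}\mu$.

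\begin{definition}
Let $\mu$ be a measure and $\xi>\mu(\{0\})$. A \emph{remainder of $\mu$ at level $\xi$} is a function
\[
 Q(z)=\frac{G(z)}{z^2k(z)^2},\qquad G\in\Nev,\quad k\in\Ent_d,
\]
such that, for every $r$, the function $zk(Q-C_r)$ extends analytically to $|z|<r$ with value $\xi$ at $0$. We define $\cc(Q)=(c_0,\dots,c_{d-2})\in\R^{d-1}$ by
\[
 Q(z)-C_1(z)=\frac\xi z+c_0+c_1z+\dots+c_{d-2}z^{d-2}+O(z^{d-1}).
\]
\end{definition}

\begin{lemma}\label{rem}
Let $Q$ be a remainder of $\mu$ at level $\xi$, and put $B=zk/\xi$.
\begin{enumerate}
\item[(i)] Every zero $t$ of $B$ is simple, and the residue $\nu_t$ of $Q-C_r$ at $t$, $r>|t|$, satisfies $\nu_t>\mu(\{t\})$.
\item[(ii)] The function $k$ is determined by $Q$ and $\mu$.
\item[(iii)] There is a measure $\tau$ of mass $\xi-\mu(\{0\})$ on $(\R\setminus\{0\})\cup\{\infty\}$, equal to $k^2\mu$ on $\R\setminus\{0\}$, such that $G(z)=z\int\frac t{t-z}\rd\tau(t)$. In particular, $\int k^2\rd\mu\le\xi$ and $|G(z)|\le\xi|z|^2/|\Im z|$.
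\end{enumerate}
\end{lemma}

\begin{proof}
As $z\to0$ non-tangentially, $G(z)/z\to\xi-\mu(\{0\})>0$. So $G(-1/z)$ is the Cauchy transform of a measure of this mass. The measure of $G$ is $t^2k^2\mu$ by Stieltjes inversion, and (iii) follows.

At a zero $t$ of $B$ of order $l$ we have $G(t+iy)=O(y^l)$, so $l=1$ by \eqref{nev}. The real number $\lim_{y\searrow0}G(t+iy)/(iy)=\xi^2B'(t)^2(\nu_t-\mu(\{t\}))$ is non-negative, and it is non-zero by \eqref{nev}. This proves (i). Hence $Q$ and $\mu$ determine $k$ up to a factor $e^P$. Then $e^{2P}$ is a quotient of Nevanlinna functions and has bounded argument in $\C^+$, so $P=0$.
\end{proof}

\begin{proposition}\label{corr}
\begin{enumerate}
\item[(i)] Let $(H,\varphi)\in\Sy_d$ have spectral measure $\mu$. Then $\mu\in\MM_d$, $\mu(\{0\})=1/m(b)$, and $Q_x$ is a remainder of $\mu$ at level $1/m(x)$.
\item[(ii)] Every remainder of a measure $\mu$ arises in this way from a system with spectral measure $\mu$, which is unique up to equivalence.
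\end{enumerate}
\end{proposition}

\begin{proof}
(i) Write $m=m(x)$. By \eqref{Qx}, $zk_x(Q_x-C_r)$ is analytic with value $1/m$ at $0$. The mass of $q_++q_-$ at $0$ is $1/m+1/(m(b)-m)$. Hence $1/m-\mu(\{0\})=\lim_{y\searrow0}iyQ_x(iy)=1/m-1/m(b)$. So $Q_x$ is a remainder, and $\mu\in\MM_d$ by Lemma~\ref{rem}\,(iii) and Proposition~\ref{class}.

(ii) Let $Q,B,\nu_t$ be as in Lemma~\ref{rem}. Suppose that $Q=Q_x$ for a system with measure $\mu$. Then $\varphi_1(x)=-B$, and \eqref{Qx} gives $\nu_t=1/(A(t)B'(t))$. Thus
\begin{equation}\label{split}
 q_++q_-=\frac{-1}{B^2Q},\qquad\text{the measure of $q_-$ is }\sum_{B(t)=0}\frac{\delta_t}{\nu_tB'(t)^2}.
\end{equation}
If $x$ is the smallest point with $m(x)=1/\xi$, then $q_-$ has no linear term. So $q_\pm$ are determined up to \eqref{alpha}, and uniqueness follows from \ref{dB}.

For existence, note that $-1/(B^2Q)\in\Nev$ has the mass $[(\nu_t-\mu(\{t\}))B'(t)^2]^{-1}$ at $t$. This is at least the mass prescribed for $q_-$, so there are $q_\pm\in\Nev$ with \eqref{split}. Take any such pair, and let $H$ be the corresponding Hamiltonian on $\R$, with $x=0$. The mass of $q_-$ at $0$ is $\xi$, hence $\int_{-\infty}^0h_{22}=1/\xi$. Remove the initial interval on which $h_{22}=0$. The solution with $\varphi(0)=(-B,-q_-B)^T$ is admissible, and $Q_0=Q$ by \eqref{Qx}. Since $\theta_1/\varphi_1$ has the residue $-\nu_t$ at $t$, the function $q-C_r^\mu$ is analytic for $|z|<r$. So the spectral measure is $\mu$.
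\end{proof}

\section{The inverse theorem}\label{sec-inv}

For a system with spectral measure $\mu$ put $\cc(H,\varphi):=\cc(Q_x)$, where $1/m(x)=1+\mu(\{0\})$.

\begin{theorem}[\textbf{Inverse Spectral Theorem}]\label{main}
For every even $d\ge2$, the map $(H,\varphi)\mapsto(\mu,\cc(H,\varphi))$ induces a bijection from the equivalence classes of $\Sy_d$ onto $\MM_d\times\R^{d-1}$.
\end{theorem}

\noindent
If the support of $\mu$ has at least $d$ points, different values of $\cc$ belong to inequivalent Hamiltonians, because then $e^{-2P}\mu=\mu$ forces $P=0$.

By Proposition~\ref{corr} it is enough to show that, for $\mu\in\MM_d$ and $\xi>\mu(\{0\})$, the map $Q\mapsto\cc(Q)$ is a bijection from the remainders of $\mu$ at level $\xi$ onto $\R^{d-1}$.

\subsection{Uniqueness}

\begin{proposition}\label{tracts}
Let $Q_1\ne Q_2$ be remainders of $\mu$ at the same level, and write $Q_1-Q_2=cz^{l-1}+O(z^l)$ with $c\ne0$, $l\ge1$. Then there are functions $u_1,\dots,u_l$ as in \ref{DCA} which vanish near $0$ and satisfy $u_j\le|\arg k_1-\arg k_2|$ in $\C^+$.
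\end{proposition}

\noindent
By \eqref{argF} and \ref{DCA} this forces $l<d$. Hence $\cc(Q_1)\ne\cc(Q_2)$, which is the required injectivity.

\begin{proof}
\textit{Step 1: an entire function.}
The function $f=z^2k_1k_2(Q_1-Q_2)=cz^{l+1}+\cdots$ is real entire. It has finite order, by Lemma~\ref{div} applied to $k_1k_2f=G_1k_2^2-G_2k_1^2$. In $\C^+$ put
\[
 N=\sqrt{G_1}\sqrt{G_2},\qquad\Phi=u+iv=\log k_2-\log k_1+\tfrac12(\log G_1-\log G_2),
\]
where $0<\arg G_i<\pi$. Then
\[
 f=2N\sinh\Phi,\qquad\Im N>0,\qquad\Phi(z)\to0\ \text{ as $z\to0$ non-tangentially}.
\]

\textit{Step 2: curves on which $v$ is bounded.}
The set $\{\Re f=0\}$ is a locally finite graph, and it has no cycles by the maximum principle. Exactly $l+1$ of its edges leave $0$ into $\C^+$, all non-tangentially. Continue them so that $|f|$ increases strictly. We obtain simple curves $\gamma_0,\dots,\gamma_l$, numbered counterclockwise, which tend to $\infty$ and meet only at $0$. They stay in $\C^+$ because $f$ is real on $\R$. The sign of $\Im f$ alternates from one curve to the next.

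On $\gamma_j$ the function $\sinh u\cos v=\Re(f/2N)$ does not vanish and has the sign of $\Im f$. Since $v$ starts from $0$,
\begin{equation}\label{ongamma}
 |v|<\pi/2\quad\text{and}\quad\sgn u=\sgn\Im f\qquad\text{on }\gamma_j .
\end{equation}
Let $D_j\subseteq\C^+$ be the domain between $\gamma_{j-1}$ and $\gamma_j$. Put $u_j=(|v|-\pi/2)^+$ in $D_j$ and $u_j=0$ elsewhere. These functions have all the asserted properties, provided that none vanishes identically.

\textit{Step 3: $u_j\not\equiv0$.}
Suppose that $|v|\le\pi/2$ in $D_j$. Let $\omega:\C^+\to D_j$ be conformal with $\omega(0)=0$ and $\omega(\infty)=\infty$. The function $if\circ\omega$ is real and strictly monotone on $\R$, and extends to an entire function by reflection. The functions $N\circ\omega$ and $ie^{\pm\Phi\circ\omega}$ have non-negative imaginary part. So $f\circ\omega$ is a polynomial by Lemma~\ref{div}, and it is $O(y^2)$ at $iy$. By monotonicity, $f(\omega(\zeta))=ic'\zeta$ with $c'\ne0$.

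The harmonic function
\[
 h=\Re\tanh\frac\Phi2=\frac{\sinh u}{\cosh u+\cos v}
\]
satisfies $\tanh(|u|/2)\le|h|\le1$ in $D_j$. By \eqref{ongamma}, $h\circ\omega$ has opposite signs on the two real half-axes, so $|h(\omega(iy))|\le\frac12$. Hence $\Phi(\omega(iy))$ is bounded, and $|N(\omega(iy))|\ge c''y$ with $c''>0$. Now \eqref{nev} gives $\Im(-1/\omega(iy))=O(1/y)$ as $y\to\infty$. As also $1/\omega(iy)\to0$, the function $-1/\omega$ is the Cauchy transform of a finite measure. Thus $\omega(\zeta)/\zeta$ has a positive non-tangential limit at $\infty$. By Rouch\'e's theorem, the far part of every ray in $\C^+$ consists of points $z=\omega(\zeta)$ with $|\zeta|=O(|z|)$. So $f=O(|z|)$ on all non-real rays. By the Phragm\'en--Lindel\"of principle $f$ is linear, contradicting $l\ge1$.
\end{proof}

\subsection{Compactness}

A limit of functions from $\Ent_d$ may acquire a factor $e^{-\sigma z^d}$. The main step towards existence is to exclude this.

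\begin{proposition}\label{closed}
Let $\mu_n\to\mu$ in total variation on bounded sets, and let $Q_n$ be remainders of $\mu_n$ at a level $\xi>\mu(\{0\})$. Assume that $k_n\to k$ and $F_n\to F$ locally uniformly, where $F_n,F\in\Ent_d$ and $\int F_n^2\rd\mu_n\le M$. Then $k\in\Ent_d$. Along a subsequence, $Q_n$ converges locally uniformly on $\C\setminus\R$ to a remainder $Q=G/(z^2k^2)$ of $\mu$ at level $\xi$, and the residues $\nu_t$ and the vectors $\cc$ converge as well.
\end{proposition}

\begin{proof}
\textit{Step 1: passage to the limit.}
By Lemma~\ref{rem}\,(iii) we may assume that $G_n\to G\in\Nev$. By Lemma~\ref{div}, the analytic functions $zk_n^2(Q_n-C_r^{\mu_n})=G_n/z-zk_n^2C_r^{\mu_n}$ converge locally uniformly in $|z|<r$. Dividing by $k_n$ on circles free of zeros of $k$, we see that $zk_n(Q_n-C_r^{\mu_n})$ converges too. This proves everything except $k\in\Ent_d$. It also gives $G\not\equiv0$, as $\xi>\mu(\{0\})$.

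The power sums $\sum t^{-j}$ over the zeros of $k_n$ are bounded for $j=d$. For $j>d$ they therefore converge to those of $k$. With Fatou's lemma for $j=d$ we obtain $k=e^{-\sigma z^d}k_0$, where $k_0\in\Ent_d$ and $\sigma\ge0$. Suppose that $\sigma>0$.

\textit{Step 2: auxiliary functions.}
The functions $\Psi_n=F_n^2Q_n$ and $\Psi=F^2Q$ have no zeros in $\C^+$. The branches
\[
 v_n=\arg\Psi_n=2\arg F_n-2\arg k_n+\arg G_n-2\arg z
\]
are uniformly bounded near $0$ and converge locally uniformly to $v=\arg\Psi$. By \eqref{argF},
\begin{equation}\label{psi}
 v_n=o(|z|^d)\ \text{ in $\C^+$ for each $n$},\qquad\log\Psi=2\sigma z^d+o(|z|^d)\ \text{ in Stolz angles}.
\end{equation}
The function $\phi_n=\Psi_n-\int\frac{F_n^2\rd\mu_n}{t-z}$ is real and meromorphic in $\C$. Its poles are real and simple, with residues $F_n(t)^2\nu_t\ge0$. Hence $\limsup\Im\phi_n\le0$ at every real point approached from $\C^+$, and
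\begin{equation}\label{imphi}
 \Im\Psi_n-M/\Im z\le\Im\phi_n\le\Im\Psi_n\qquad\text{in }\C^+.
\end{equation}
By Lemma~\ref{div} applied to $z\phi_n$, the functions $\phi_n-\xi/z$ are uniformly bounded near $0$.

Let $R_1,\dots,R_d$ be the rays in $\C^+$ with $d\arg z\in\{\frac{3\pi}4,\frac{5\pi}4\}+2\pi\mathbb Z$, numbered counterclockwise. Along $R_j$ we have $\Psi\to0$ and $(-1)^{j-1}v\to+\infty$. So there is $T>0$ such that, for every $\rho$ and all $n\ge n(\rho)$,
\begin{equation}\label{rays}
 \Im\phi_n<T\quad\text{and}\quad(-1)^{j-1}v_n>-T\qquad\text{on }R_j\cap\{|z|\le\rho\}.
\end{equation}

\textit{Step 3: a barrier.}
On the rays $\arg z=\frac\pi{4d}$ and $\arg z=\pi-\frac\pi{4d}$ both $|\Psi|$ and $|v|$ tend to infinity. By \eqref{imphi} there are points $\zeta_+,\zeta_-$, one on each ray, with $\Im\phi_n(\zeta_\pm)>T$ for all large $n$.

For $T'>0$, the closure of a component of $\{z\in\C^+:\Im\phi_n>T'\}$ does not meet $\R$. So $\Im\phi_n$ is unbounded on it, by Liouville's theorem for subharmonic functions. Using nested components, we find paths from $\zeta_\pm$ to $\infty$ in $\C^+$ on which $\Im\phi_n>T$. On these paths $\Im\Psi_n>0$, and therefore $|v_n-v_n(\zeta_\pm)|<\pi$. Together with the segment $[\zeta_-,\zeta_+]$ they form a curve $\Gamma_n\subseteq\C^+$ with both ends at $\infty$. On it $|v_n|<L$, where $L>T$ does not depend on $n$.

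\textit{Step 4: counting tracts.}
Choose $\rho>|\zeta_\pm|$ so large that the points $z_j\in R_j$ with $|z_j|=\rho$ satisfy $(-1)^{j-1}v(z_j)>L$. Fix a large $n$ for which the same holds for $v_n$ and \eqref{rays} is valid. Let $\Omega_j$ be the component of $\{|v_n|>L\}$ containing $z_j$.

By \eqref{rays}, the segment $[0,z_j]$ meets $\Gamma_n$ in just one point $p_j$, where it crosses $[\zeta_-,\zeta_+]$. So $\Gamma_n$ separates $\Omega_j$ from $\R$. Hence $|v_n|-L$ on $\Omega_j$, extended by zero, is subharmonic in $\C$. In particular, $\Omega_j$ is unbounded.

Suppose that $\Omega_i=\Omega_l$ with $i<l$. Then $l-i$ is even; put $j=i+1$. Form a closed curve from $[p_i,z_i]$, a path in $\Omega_i$ to $z_l$, and the segments $[z_l,p_l]$ and $[p_l,p_i]$. On this curve $(-1)^{i-1}v_n>-L$, so it avoids $\Omega_j$. By \eqref{rays} it meets $[0,z_j]$ only at the crossing $p_j$, so it winds around $z_j$. This is impossible since $\Omega_j$ is unbounded.

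Thus $\Omega_1,\dots,\Omega_d$ are disjoint, and \ref{DCA} contradicts \eqref{psi}. Hence $\sigma=0$.
\end{proof}

\begin{proposition}\label{compact}
Let $\mu\in\MM_d$ and $\mu_n=\mu|_{[-n,n]}$. Let $Q_n$ be remainders of $\mu_n$ at a level $\xi$ such that $\cc(Q_n)$ is bounded. Then $(k_n)$ is a normal family. Consequently, a subsequence of $(Q_n)$ converges to a remainder of $\mu$ as in Proposition~\ref{closed}.
\end{proposition}

\begin{proof}
Choose $F\in\Ent_d\cap L^2(\mu)$. Write $\log k_n=\sum_ja_{n,j}z^j$ and $\lambda_n=\max_{j\le d}|a_{n,j}|^{1/j}$. Since $-da_{n,d}=\sum t^{-d}$ and $\log|E(w)|\le C|w|^d$, it suffices to show that $\lambda_n$ is bounded.

Suppose that $\lambda_n\to\infty$ along a subsequence. Then $\tilde Q_n(z)=Q_n(z/\lambda_n)/\lambda_n$ is a remainder at level $\xi$ of the image $\tilde\mu_n$ of $\mu_n$ under $t\mapsto\lambda_nt$. These measures tend to $\mu(\{0\})\delta_0$ in total variation on bounded sets. We may assume that $k_n(z/\lambda_n)\to\tilde k$, and $\tilde k\not\equiv1$ by the choice of $\lambda_n$. Moreover,
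\[
 \tilde Q_n(z)-C_1^{\tilde\mu_n}(z)=\frac1{\lambda_n}(Q_n-C_1^\mu)\Bigl(\frac z{\lambda_n}\Bigr)+\int_{1/\lambda_n\le|t|<1}\frac{\rd\mu(t)}{\lambda_nt-z},
\]
which shows that $\cc(\tilde Q_n)\to0$. Apply Proposition~\ref{closed} with $F_n(z)=F(z/\lambda_n)\to1$. We obtain a remainder of $\mu(\{0\})\delta_0$ with $\cc=0$ and entire function $\tilde k$. But $(\xi-\mu(\{0\}))/z$ is also a remainder with $\cc=0$, and its entire function is $1$. This contradicts uniqueness.
\end{proof}

\subsection{Existence}\label{sec-ex}

\begin{proof}[Proof of Theorem~\ref{main}]
Only surjectivity remains to be shown.

\textit{Step 1: compact support.}
Let $\mu$ be supported in $[-R,R]$. For $P\in\Pol_d$ let $H_P$ be the Hamiltonian on $[0,\infty)$ with Weyl coefficient $q_P=\int\frac{e^{2P}\rd\mu}{t-z}$. Let $\theta^0,\varphi^0$ be its solutions with initial values $(1,0)^T$, $(0,1)^T$. Then $(H_P,e^P\varphi^0)\in\Sy_d$ has spectral measure $\mu$, and its remainder at level $\xi$ is
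\begin{equation}\label{QP}
 Q^P=e^{-2P}\Bigl(q_P-\frac{\theta^0_1(x)}{\varphi^0_1(x)}\Bigr),\qquad m(x)=1/\xi .
\end{equation}
The associated function $G$ is analytic and strictly increasing on each half-line outside $[-R,R]$. So $k$ has at most two zeros there, and finitely many in all. Being real and of Cartwright class, $\varphi_1^0(x)$ is therefore a polynomial. Thus $k=e^Pp$ with a polynomial $p$.

Consider the map $P\mapsto\cc(Q^P)$ from $\Pol_d$ to $\R^{d-1}$.
\begin{itemize}
\item It is continuous by \ref{dB}. Indeed, if $P_n\to P$, the points $x_n$ in \eqref{QP} stay bounded because $1/\xi<m(b)$, and each accumulation point satisfies $m(x)=1/\xi$.
\item It is injective. Equal values give equal remainders and hence equal functions $e^Pp$, which determine $P$.
\item It is proper. If $\cc(Q^{P_n})$ is bounded, then $e^{P_n}p_n$ is a normal family by Proposition~\ref{compact}. The zeros of $p_n$ are then bounded in number and bounded away from $0$. So the Taylor coefficients of $\log p_n$, and hence those of $P_n$, are bounded.
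\end{itemize}
The range is open by invariance of domain and closed by properness. So it is $\R^{d-1}$.

\textit{Step 2: the general case.}
Let $\mu\in\MM_d$ and $\cc\in\R^{d-1}$. By Step 1, each $\mu|_{[-n,n]}$ has a remainder $Q^{P_n}$ at level $\xi$ with $\cc(Q^{P_n})=\cc$. By Proposition~\ref{compact}, a subsequence converges to a remainder $Q$ of $\mu$ with $\cc(Q)=\cc$.
\end{proof}

\noindent
By uniqueness, \emph{every} remainder of $\mu$ is a limit as in Step 2.

\begin{center}{\Large\bf PART II:\\[1ex] Applications in the Hilbert--Schmidt Class}\end{center}

\noindent
From now on $d=2$.

\section{Measures of subexponential growth}\label{sec-sub}

\begin{theorem}[\textbf{Existence and Uniqueness}]\label{subexp}
Assume that $\int e^{-\eps|t|}\rd\mu(t)<\infty$ for every $\eps>0$. Then, up to equivalence, exactly one system in $\Sy_2$ has spectral measure $\mu$ and satisfies \eqref{N}.
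\end{theorem}

\noindent
The systems of \cite{LW} belong to $\Sy_2$ and satisfy \eqref{N} by \cite[Theorem~4.5]{LW}. So the theorem contains the global uniqueness theorem for spectral measures proved there, and for measures of power growth it produces the same Hamiltonians.

We need three lemmas. For $k\in\Ent_2$ with zeros $t_j$ write $\kappa=k'(0)$ and $S=\sum t_j^{-2}$. A family of such functions is normal if $\kappa$ and $S$ are bounded, and tends to $1$ locally uniformly if and only if $\kappa,S\to0$.

\begin{lemma}\label{norm}
Condition \eqref{N} holds if and only if $k_x\to1$ locally uniformly as $x\searrow a$.
\end{lemma}

\begin{proof}
Put $\beta(x)=\partial_zA(x;0)$. By \eqref{can}, $\beta'=h_{12}$ and
\begin{equation}\label{ode}
 \partial_x(e^{\beta z}B)=ze^{\beta z}A\,h_{22}.
\end{equation}
Assume \eqref{N}. Since $A(x;\cdot)\in\Ent_2$, the relations $|A(x;i)|\to1$ and $A(x;1)\to1$ give $A\to1$ locally uniformly and $\beta\to0$. Integrating \eqref{ode} from $a$ yields $k_x\to1$.

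Conversely, let $k_x\to1$. The coefficients of $z^2$ in \eqref{ode} give $((\kappa+\beta)/m)'=-2\kappa m'/m^2$. As $\kappa\to0$, integration shows that $\beta\to0$. The function $\tilde q=mq_-+1/z$ belongs to $\Nev$, its poles tend to infinity, and $A=k_x(1-z\tilde q)$. In particular, $\tilde q(0)=\kappa-\beta\to0$. In Lemma~\ref{rem}\,(iii) we have $m\tau\to\delta_\infty$ weakly, so $mG(i)\to i$. From $m(q_++q_-)=-1/(mG)$ we get
\[
 0\le\Im\tilde q(i)\le\Im\frac{-1}{mG(i)}-1\to0 .
\]
By the Herglotz representation, $\tilde q\to0$ locally uniformly in $\C$. Hence $A\to1$, and clearly $B\to0$.
\end{proof}

With a remainder we associate two independent random variables
\[
 X=-2\kappa+\sum_j\frac{Y_j-2}{t_j},\qquad Z=\frac YW .
\]
Here the $Y_j$ have density $se^{-s}$ and $Y$ has density $e^{-s}$ on $(0,\infty)$, the law of $W$ is $\tau$ normalized, and all are independent. Then
\begin{equation}\label{char}
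 \Ex e^{zX}=k(z)^{-2},\qquad zQ(z)=\bigl(\xi-\mu(\{0\})\bigr)\,\Ex e^{z(X+Z)},\qquad z\in i\R\setminus\{0\}.
\end{equation}
For $\mu$ as in Theorem~\ref{subexp} we consider the two conditions
\begin{equation}\tag{T$_\pm$}
 \bigl(\xi-\mu(\{0\})\bigr)\,\Prob\bigl(\pm(X+Z)>\eps\bigr)\le\int_{t\ne0}e^{-\eps|t|}\rd\mu(t)\qquad\text{for all }\eps>0 .
\end{equation}
By L\'evy's continuity theorem, each is preserved under limits of remainders.

\begin{lemma}\label{prob}
\begin{enumerate}
\item[(i)] If $X+Z$ is tight for a family of remainders, then the functions $k$ form a normal family. If $X+Z\to0$ in probability, then $k\to1$.
\item[(ii)] The remainder \eqref{QP} of $\mu_n=\mu|_{[-n,n]}$ with $P=sz$ satisfies {\rm(T$_+$)} if $s\ge0$, and {\rm(T$_-$)} if $s\le0$. Hence every remainder of $\mu$ satisfies at least one of the two conditions.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Since $|\Ex e^{iy(X+Z)}|\le(1+y^2S)^{-1}$, the number $S$ is bounded, or tends to $0$, respectively. The variable $X+2\kappa$ is centred with variance $2S$. So $Z-2\kappa$ is tight, or tends to $0$. Away from $0$ the law of $Z$ has a density bounded by $1/|s|$ at $s$. Hence $\kappa$ is bounded, or tends to $0$.

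(ii) In \eqref{QP}, $\theta_1^0/\varphi_1^0$ is a rational Nevanlinna function; let $\nu$ be its measure. Since $zQ^P$ is bounded on $i\R$,
\[
 e^{2sz}zQ^P(z)=\text{const}+\int_{t\ne0}\frac t{t-z}\,\rd(e^{2st}\mu_n-\nu)(t).
\]
Let $s\ge0$. Inverting the Fourier transform in \eqref{char}, we find that the left-hand side of (T$_+$) equals $\int_{t>0}e^{-(\eps+2s)t}\rd(e^{2st}\mu_n-\nu)$. This gives (T$_+$), and the case $s\le0$ is symmetric. The last assertion follows from the approximation in \S\ref{sec-ex}.
\end{proof}

\begin{lemma}\label{phase}
Let a system with measure $\mu$ as in Theorem~\ref{subexp} satisfy \eqref{N}, and let $k=k_{x_0}$. Then
\[
 \int_1^\infty|\arg k(iy)|\,y^{-1-\rho}\,\rd y=o\Bigl(\frac1{\rho-1}\Bigr),\qquad\rho\searrow1 .
\]
\end{lemma}

\begin{proof}
\textit{Step 1: an estimate near $a$.}
Fix $\eps>0$. For $x$ near $a$ put $m=m(x)$ and $\lambda=\frac1{8\eps}\log\frac1m$; this number takes all large values. Consider the variables $X,Z$ of $Q_x$. Both tend to $0$ in probability, since $k_x\to1$ and $m\tau\to\delta_\infty$. Assume that $Q_x$ satisfies (T$_+$); the other case is symmetric. For $x$ close to $a$,
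\[
 \Prob(X>-\eps)\ge\tfrac12,\qquad\Prob(X>2\eps)\le2\,\Prob(X+Z>\eps)\le\tfrac12m^{3/4}.
\]
The law of $X$ is a limit of convolutions of log-concave laws, so $t\mapsto\Prob(X>t)$ is log-concave. Hence $\Prob(X>t)\le m^{t/(4\eps)}=e^{-2\lambda t}$ for $t\ge2\eps$, and $\Ex e^{\lambda X}\le e^{2\eps\lambda}+1$. It follows that $\lambda/t_j<1$ for all zeros $t_j$ of $k_x$, and that $k_x(\lambda)^{-2}\le e^{2\eps\lambda}+1$. We have $|\kappa|\le\eps$, and $-\log E(w)\ge c\min\{|w|,w^2\}$ for $w<1$. Therefore
\[
 \sum_j\min\{|\lambda/t_j|,|\lambda/t_j|^2\}\le C\eps\lambda .
\]
Consequently, with constants independent of $\eps$ and $x$,
\begin{equation}\label{low}
 |\log k_x(z)|\le C\eps\lambda\ \text{ for $|z|=\lambda$ in a fixed Stolz angle},\qquad
 \int_{-\lambda}^\lambda\bigl|\log|k_x|\bigr|\,\rd t\le C\eps\lambda^2 .
\end{equation}

\textit{Step 2: lower bounds for $k$.}
By \ref{dB}, $\int_a^x\varphi^*H\varphi=|B|^2\Im q_-/\Im z$. The mass of $q_-$ at $0$ gives a lower bound at $x$, and \eqref{nev} gives an upper bound at $x_0$:
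\[
 e^{-8\eps\lambda}|k_x(z)|^2\le\int_a^x\varphi^*H\varphi\le\int_a^{x_0}\varphi^*H\varphi\le C\frac{(1+|z|)^4}{(\Im z)^2}|k(z)|^2 .
\]
Further, $|k_x(t+i)|\ge|k_x(t)|$. Summing over the zeros of $k$, each of which contributes at most $\pi$, we also get $\int_{-\lambda}^\lambda\log|k(t+i)/k(t)|\,\rd t=o(\lambda^2)$. As $\eps$ was arbitrary, \eqref{low} yields
\begin{equation}\label{star}
 \log^-|k(z)|=o(|z|)\ \text{ in Stolz angles},\qquad\int_{-r}^r\log^-|k|\,\rd t=o(r^2).
\end{equation}

\textit{Step 3: the argument of $k$.}
Now let $t_j$ be the zeros of $k$. In the sector $\eta<\arg z<\pi-\eta$, the function $\log|k|+C(1+\Im z)$ is positive and harmonic for large $C$. Thus $\sum\log(1+y^2/t_j^2)=2\log|k(iy)|=O(y^{\pi/(\pi-2\eta)})$, and $\sum|t_j|^{-\rho}<\infty$ for every $\rho>1$. For $1<\rho\le\frac32$, termwise integration gives
\[
 \int_0^\infty\frac{\log|k(t)k(-t)|}{t^{1+\rho}}\,\rd t=\frac\pi\rho\cot\frac{\pi\rho}2\sum_j|t_j|^{-\rho}\le0,\qquad
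 \frac{\arg k(iy)}y=\frac1\pi\int_\R\frac{\log|k(t)|}t\,\frac{y\,\rd t}{t^2+y^2}.
\]
The second formula is Poisson's formula for $\Re(z^{-1}\log k)$. The first one and \eqref{star} imply
\[
 \int_{|t|>1}\frac{|\log|k||}{|t|^{1+\rho}}\,\rd t\le2\int_{|t|>1}\frac{\log^-|k|}{|t|^{1+\rho}}\,\rd t+O(1)=o\Bigl(\frac1{\rho-1}\Bigr).
\]
Insert this in the second one and use $\int_1^\infty y^{1-\rho}(t^2+y^2)^{-1}\rd y\le C\min\{1,|t|^{-\rho}\}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{subexp}]
\textit{Uniqueness.}
Suppose that there are two inequivalent systems. By Propositions~\ref{corr} and \ref{tracts} there is a subharmonic function $u\ge0$, $u\not\equiv0$, which vanishes near $0$ and outside $\C^+$ and satisfies $u\le|\arg k_1|+|\arg k_2|=o(|z|^2)$. Put $I(\vartheta)=\int_0^\infty u(re^{i\vartheta})r^{-1-\rho}\rd r$.

By the Phragm\'en--Lindel\"of principle, $u$ is dominated in each quadrant by the Poisson integral of its boundary values. With Lemma~\ref{phase} this gives
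\[
 I(\vartheta)\le\frac{I(\pi/2)}{\sin(\pi\rho/2)}=o\Bigl(\frac1{\rho-1}\Bigr),\qquad0<\vartheta<\pi .
\]
On the other hand, the mean $r^{-1}\int_0^\pi u(re^{i\vartheta})\sin\vartheta\,\rd\vartheta$ is non-decreasing by Carleman's formula, and it is eventually positive. So $\int_0^\pi I(\vartheta)\sin\vartheta\,\rd\vartheta\ge c/(\rho-1)$, a contradiction.

\textit{Existence.}
Note that $\mu\in\MM_2$. Let $(H_n,\varphi_n)$ be the system from \S\ref{sec-ex} for $\mu|_{[-n,n]}$ and $P=0$. Its remainders at all levels satisfy both (T$_+$) and (T$_-$). Fix a level $\xi$. By Lemma~\ref{prob}\,(i) and Proposition~\ref{closed}, a subsequence of the remainders at this level converges to a remainder $Q$ of $\mu$.

Pass to equivalent systems which have trace $1$, attain the level $\xi$ at $x=0$, and satisfy $\Re q_{-,n}(i)=0$ there. The sums $q_{+,n}+q_{-,n}$ converge, so $q_{\pm,n}\to q_\pm\in\Nev$ along a further subsequence. Since $B_n$ and the residues converge, $q_\pm$ satisfy \eqref{split}. They define a system $(H,\varphi)\in\Sy_2$ with spectral measure $\mu$.

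By the continuity statement in \ref{dB} and by \eqref{Qx}, we have $m_n(x)\to m(x)$ and $Q_{n,x}\to Q_x$ whenever $0<m(x)<m(b)$. So every $Q_x$ satisfies both (T$_\pm$). As $x\searrow a$ the level tends to infinity, and hence $X+Z\to0$ in probability. Lemmas~\ref{prob}\,(i) and \ref{norm} give \eqref{N}.
\end{proof}

\section{Lebesgue measure and strings}

\subsection{The systems with Lebesgue spectral measure}

The \emph{free system} is $H=\diag(\pi,1/\pi)$ on $(0,\infty)$ with $\varphi(0;z)=(0,1)^T$. The \emph{Airy system} is the canonical form of the Stark equation $-w''-xw=zw$ on $\R$. Put $w_1=-\pi\Bi(-x)$, $w_2=\Ai(-x)$ and $H=(w_iw_j)_{i,j=1}^2$. The substitution $w=y_1w_1+y_2w_2$, $w'=y_1w_1'+y_2w_2'$ leads to \eqref{can}, and we let $\varphi$ correspond to $w=\Ai(-x-z)$. It has order $\frac32$ and is admissible, so $H\in\HH_2$. For $c\in\R\setminus\{0\}$ put
\[
 H_c=|c|DHD,\qquad\varphi_c(x;z)=D\varphi(x;cz),\qquad D=\diag(\sgn c,1).
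\]

\begin{theorem}\label{airy}
Up to equivalence, the systems in $\Sy_2$ with Lebesgue spectral measure are the free system and the systems $(H_c,\varphi_c)$, $c\ne0$. These are pairwise inequivalent. For $\eps\ne0$, no system in $\Sy_2$ with spectral measure $e^{\eps t}\rd t$ satisfies \eqref{N}.
\end{theorem}

\begin{proof}
The free system has $q=i\pi$ in $\C^+$ and $\cc=0$. For the Airy system let $\theta$ correspond to $-\pi\Bi(-x-z)$. Since $(\Bi+i\Ai)(-x-z)$ decays as $x\to\infty$ for $z\in\C^+$, again $q=i\pi$. With the Airy functions evaluated at $s=-x$, we have $m=\Ai'^2-s\Ai^2$ and
\[
 B=mz+\tfrac12\Ai^2z^2+O(z^3),\qquad\theta_1=1+\pi(\Ai'\Bi'-s\Ai\Bi)z+O(z^2).
\]
As $q-C_1$ vanishes at $0$,
\[
 \cc(Q_x)=\frac{\pi(\Ai'\Bi'-s\Ai\Bi)}m-\frac{\Ai^2}{2m^2}.
\]
By the standard asymptotics, this tends to $-\infty$ as $s\to+\infty$ and to $0$ as $s\to-\infty$. The system $(H_c,\varphi_c)$ has Lebesgue measure too, and its remainder at level $1$ is $\sgn(c)Q_x(cz)$ with $m(x)=1/|c|$. So $\cc(H_c,\varphi_c)$ takes every non-zero value, and the list is complete by Theorem~\ref{main}. The type of $B$ with respect to the order $\frac32$ determines $|c|$, and the side on which its zeros accumulate determines $\sgn c$.

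The systems with measure $e^{\eps t}\rd t$ arise by multiplying $\varphi$ by $e^{-\eps z/2}$. Then $k_x'(0)$ equals $-\eps/2$ or $c\Ai^2/(2m)-\eps/2$. Since $\Ai^2/(2m)\sim\sqrt s$, neither tends to $0$ at the left endpoint. Now apply Lemma~\ref{norm}.
\end{proof}

\subsection{Diagonal Hamiltonians}

\begin{theorem}\label{strings}
Each diagonal $H\in\HH_2$ has exactly one admissible solution with $\varphi_2$ even in $z$. Assigning to $H$ the corresponding spectral measure gives a bijection from the diagonal Hamiltonians in $\HH_2$, modulo reparameterization, onto the even measures in $\MM_2$.
\end{theorem}

\begin{proof}
Changing the sign of $h_{12}$ replaces $q_\pm(z)$ by $-q_\pm(-z)$. So $H$ is diagonal if and only if $q_\pm$ are odd. In that case the poles of $q_-$ are symmetric, and exactly one choice in Lemma~\ref{adm} makes $A$ even and $B$ odd. These parities then hold for all $x$.

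The reflection $h_{12}\mapsto-h_{12}$, $\varphi\mapsto(-\varphi_1(x;-z),\varphi_2(x;-z))^T$ reflects $\mu$ and changes the sign of $\cc$. It fixes our system, so $\mu$ is even and $\cc=0$. Injectivity follows from Theorem~\ref{main}, since \eqref{alpha} preserves diagonality only for $\alpha=0$.

Conversely, let $\mu\in\MM_2$ be even, and let $Q$ be a remainder with $\cc(Q)=0$. By uniqueness, $Q(z)=-Q(-z)$. Hence $k$ is even and $\nu_{-t}=\nu_t$, so $q_\pm$ in \eqref{split} can be chosen odd.
\end{proof}

A string of entrance type is a mass distribution $\mathfrak m$ on the line with $\mathfrak m(-\infty)=0$ and $\int_{-\infty}|y|\,\rd\mathfrak m(y)<\infty$. Taking $h_{11}\rd x$ as length and $h_{22}\rd x$ as mass identifies these strings, up to translation, with the diagonal Hamiltonians in $\HH_2$. The spectral parameter of the string is $z^2$, and its spectral measure is the image of $\mu$ under $t\mapsto t^2$; cf.\ \cite[\S7]{LW}. Theorem~\ref{strings} thus supplies the characterization missing in \cite[\S2]{K13}: \emph{a measure on $[0,\infty)$ is the spectral measure of a string of entrance type if and only if it is the image under $t\mapsto t^2$ of an even measure with $\sum_j4^{-j}N_\eps(2^j)<\infty$ for all $\eps>0$.}

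\end{document}
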